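\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\def\R{\mathbb{R}}
\def\e{\mathrm{e}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Convexity of complete translating graphs in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete translating graph over a convex domain $D\neq\R^n$ is convex, for every $n$. This extends the Spruck--Xiao theorem for non-entire graphs to all dimensions, with no assumption on curvature, growth or symmetry. The same conclusion holds for ancient mean convex flows of bounded curvature that sweep out a proper convex domain. As an application we determine the domains of all complete translating graphs in $\R^4$. They are $\R^3$, the slabs of width at least $\pi$, and the sides of the nonflat properly embedded minimal surfaces of bounded curvature, dilated by at least a critical factor.
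\end{abstract}

\section{Introduction.}
Let $z$ be the last coordinate of $\R^{n+1}$. A hypersurface $\Sigma$ is critical for the weighted area
\begin{equation}\label{area}
{\cal A}(\Sigma)=\int_\Sigma \e^z\,d\Sigma
\end{equation}
exactly when $\Sigma+t\vec e_{n+1}$ moves by mean curvature. These \emph{translating solitons} are the minimal hypersurfaces of Ilmanen's metric $\e^{2z/n}\langle\cdot,\cdot\rangle$. For the graph of a function $u$ on a domain $D\subseteq\R^n$ the equation is
\begin{equation}\label{eq}
\dv\frac{Du}{W}=\frac1W,\qquad W=\sqrt{1+|Du|^2}.
\end{equation}
In $\R^3$, Mart\'inez and Mart\'inez-Trivi\~no \cite{MM} recover a translating soliton from its Gauss map by a Weierstrass type formula. The basic global question about that map is what happens when it takes values in a hemisphere, as it does for a graph. By \eqref{eq} a translating graph is mean convex, and one asks whether completeness forces it to be convex. The following is known.
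\begin{itemize}
\item For $n=2$ it does, by the theorem of Spruck and Xiao \cite{SX}. On this rests the classification of complete translating graphs in $\R^3$ by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}; see also \cite{Sh,W}.
\item For $n\ge3$ convexity has been obtained under further hypotheses, such as two-convexity \cite{SpS,XY} or a cylindrical blow-down of multiplicity one \cite{BL}. The latter never holds in a slab. Slabs contain many convex examples, and their theory \cite{BLL,BLT1,BLT2,W} takes convexity as an assumption.
\item For $n\ge8$, D\'avila, del Pino and Wei \cite{DPW} have found entire solutions of \eqref{eq} that are not convex.
\end{itemize}

Our main result, Theorem \ref{main}, settles the question for all graphs that are not entire:
\begin{quote}
In every dimension, a complete translating graph over a domain $D\neq\R^n$ is convex if and only if $D$ is convex. In that case $D$ is a slab of width at least $\pi$.
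\end{quote}
So, in contrast with the entire case, there is no critical dimension.

In Section 2 we show that an ancient flow with Euclidean area growth which lies in a half-space lies in a slab. This is due to Wang \cite{W} for convex flows, and it is false for general ancient flows \cite{Ma}; see \cite{CM} for other restrictions on the convex hull. In Section 3 we prove convexity, first for ancient flows of bounded curvature and then for translating graphs. We use two ideas from White's work on mean convex flows \cite{Wh1,Wh2}: one-sided minimization, and the strong maximum principle for the ratio $\kappa_1/H$ of the least principal curvature to the mean curvature. In a slab this ratio degenerates near the walls, where $H$ tends to zero. There we divide by a different Jacobi field, the component of the Gauss map orthogonal to the walls.

In Section 4 we apply the result to the following problem of Jenkins--Serrin type:
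\begin{quote}
Find all domains of $\R^3$ over which there is a complete translating graph.
\end{quote}
The answer is given by Theorems \ref{nec} and \ref{suf}. It shows that every nonflat properly embedded minimal surface of bounded curvature produces complete mean convex translating solitons in $\R^4$ which are not convex. Hence the condition on $D$ above cannot be dropped for any $n\geq 3$. Entire graphs are not treated in this paper.

\section{Ancient flows in a half-space}
Throughout, $n\ge2$ and $|E|$ is the $n$-dimensional Hausdorff measure of a set $E\subset\R^{n+1}$. Let $\{M_t\}_{t\le0}$ be a smooth mean curvature flow of complete, connected, embedded hypersurfaces contained in an open set $\Omega\subseteq\R^{n+1}$. We say that the flow \emph{sweeps out} $\Omega$ if
\begin{itemize}
\item $M_t$ is the boundary in $\Omega$ of a relatively closed region $K_t\subset\Omega$,
\item the mean curvature $H=\dv\nu$ is positive, $\nu$ being the outer unit normal of $K_t$,
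\item the $M_t$ foliate $\Omega\setminus\operatorname{int}K_0$, so that $\bigcup_{t\le 0} K_t=\Omega$.
\end{itemize}
If $\Sigma$ is a complete graph solving \eqref{eq}, then $M_t=\Sigma+t\vec e_{n+1}$ sweeps out $D\times\R$, with
\begin{equation}\label{graph}
K_t=\{z\ge u+t\},\qquad \nu=\frac{(Du,-1)}{W},\qquad H=\frac1W\le1 .
\end{equation}
We begin with one-sided minimization, cf.\ \cite{Wh1}. The reduced boundary of a set $F$ of finite perimeter is denoted by $\partial^*F$.

\begin{lemma}\label{om}
Suppose that $\{M_t\}$ sweeps out a convex set $\Omega$ and that $H$ is bounded. Then, for every $t$:
\begin{itemize}
\item[(i)] $|\partial^*F\cap M_t|\le|\partial^*F\setminus M_t|$ for every bounded set $F\subset\R^{n+1}\setminus K_t$ of finite perimeter.
\item[(ii)] $|M_t\cap B|\le|\partial B\setminus K_t|$ for every convex open set $B\Subset\Omega$. Moreover, with $\Lambda=|\mathbb{S}^n|$,
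\begin{equation}\label{growth}
|M_t\cap B_R(X)|\le\Lambda R^n\qquad\text{for all } X\in\R^{n+1},\ R>0 .
\end{equation}
\item[(iii)] $M_t$ is properly embedded in $\R^{n+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
The normals of the foliation form a smooth unit field $\nu$ on $\Omega\setminus\operatorname{int}K_0$ with $\dv\nu=H>0$. On $\partial^*F\cap M_t$ the outer normal of $F$ is $-\nu$. So (i) follows from the divergence theorem if $F\Subset\Omega$. In general, exhaust $\Omega$ by convex open sets $\Omega_k\Subset\Omega$. Intersection with a convex set does not increase perimeter, so
$$2\,|\partial^*F\cap M_t\cap\Omega_k|\le|\partial^*(F\cap\Omega_k)|\le|\partial^*F|,$$
and we let $k\to\infty$.

Taking $F=B\setminus K_t$ gives the first part of (ii), and $B=B_R(X)\cap\Omega_k$ gives \eqref{growth}.

Since $M_t$ is complete and $H$ is bounded, the Michael--Simon inequality \cite{MS} gives a positive lower bound for the area of intrinsic unit balls. By \eqref{growth}, a bounded subset of $\R^{n+1}$ cannot contain infinitely many disjoint such balls. This proves (iii).
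\end{proof}

Given a centre $(X_0,t_0)$, put, for $t<t_0$,
$$\Phi=\big(4\pi(t_0-t)\big)^{-n/2}\,\e^{-\frac{|X-X_0|^2}{4(t_0-t)}},\qquad S=-H\nu+\frac{(X-X_0)^\perp}{2(t_0-t)} .$$
Along a smooth proper flow satisfying \eqref{growth}, the weighted form of Huisken's monotonicity formula \cite[Chapter 4]{E} states that
\begin{equation}\label{mono}
\frac{d}{dt}\int_{M_t}f\,\Phi=-\int_{M_t}f\,|S|^2\,\Phi
\end{equation}
for every nonnegative affine function $f$ on the flow. If $X_0\in M_{t_0}$, the integral on the left tends to $f(X_0)$ as $t\to t_0$.

\begin{proposition}\label{half}
Let $\{M_t\}_{t\le0}$ be a smooth, properly embedded mean curvature flow satisfying \eqref{growth} for some $\Lambda$. If a coordinate function $x$ is positive on $\bigcup_t M_t$, then it is bounded there.
\end{proposition}
\begin{proof}
The constants $C$ depend only on $n$ and $\Lambda$. Let $\Phi$ and $S$ be centred at $(0,0)$, put
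$$I(T)=\int_{M_{-T}}x\,\Phi,$$
and let $\sigma$ be the measure $|S|^2\Phi\,dM_t\,dt$ on the part $t\le-1$ of the flow. By \eqref{mono} with $f=1$ and \eqref{growth}, $\sigma$ is finite. Hence $\varepsilon(T):=\sigma\{t\le-T\}$ tends to zero as $T\to\infty$.

For a cut-off function $\phi$ on $\R^{n+1}$ one has $\frac{d}{dt}\int\phi^2\le-\frac12\int H^2\phi^2+2\int|D\phi|^2$. Therefore
$$\int_{-2T}^{-T}\int_{M_t\cap B_\rho(0)}H^2\le C\rho^n\qquad\text{for }\rho\ge\sqrt T .$$
Since $|S|^2\le2H^2+|X|^2/(2t^2)$, summing over dyadic annuli shows that the integral of $|X|^4\,d\sigma$ over $\{-2T\le t\le-T\}$ is at most $CT^2$. Summing over dyadic values of $T$,
\begin{equation}\label{moment}
\int_{\{t\ge-2R^2\}}|X|^4\,d\sigma\le CR^4 .
\end{equation}

For large $R$ define
$$h(R)=\sup\{x(X):\ X\in M_t,\ |X|\le R,\ -R^2\le t\le0\}.$$
This function is nondecreasing and $0<h(R)\le R$. As $h(R)/R^2\to0$, there are arbitrarily large $R$ such that $h(\rho)/\rho^2\le2h(R)/R^2$ for all $\rho\ge R$. For any such $R$,
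\begin{equation}\label{good}
x\le2\Big(2+\frac{|X|^2}{R^2}\Big)h(R)\qquad\text{on }M_t,\quad -2R^2\le t\le0 .
\end{equation}

Let $X_0\in M_{t_0}$ with $|X_0|\le R$ and $-R^2\le t_0\le0$. Formula \eqref{mono}, centred at $(X_0,t_0)$, gives
$$x(X_0)\le(4\pi R^2)^{-n/2}\int_{M_{-2R^2}}x\,\e^{-|X-X_0|^2/8R^2}.$$
By \eqref{growth} and \eqref{good} there is $L=L(n,\Lambda)$ such that the region $|X|\ge LR$ contributes at most $h(R)/2$. The region $|X|\le LR$ contributes at most $C\,I(2R^2)$, because $x>0$. Taking the supremum over $(X_0,t_0)$, we get
\begin{equation}\label{hI}
h(R)\le C\,I(2R^2).
\end{equation}

On the other hand, let $1\le T\le2R^2$ and $\varepsilon(T)\le1$. From \eqref{mono}, \eqref{good}, the Cauchy--Schwarz inequality and \eqref{moment},
\begin{equation}\label{Ih}
I(2R^2)-I(T)=\int_{\{-2R^2\le t\le-T\}}x\,d\sigma\le C\sqrt{\varepsilon(T)}\;h(R).
\end{equation}
Fix $T$ with $\varepsilon(T)$ small enough. Then \eqref{hI} and \eqref{Ih} give $h(R)\le C\,I(T)$ for arbitrarily large $R$. So $h$ is bounded.
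\end{proof}

\begin{proposition}\label{slab}
Suppose that $\{M_t\}$ sweeps out a convex set $\Omega\ne\R^{n+1}$ and that $H$ is bounded. Then $\Omega$ is a slab and every $K_t$ is closed in $\R^{n+1}$.
\end{proposition}
\begin{proof}
Place the origin on $M_0$ and centre $\Phi$ at $(0,0)$. Along the trajectory of the flow through the origin, $S\to-H\nu/2\ne0$ as $t\to0$. So \eqref{mono} gives
\begin{equation}\label{theta}
\Theta:=\lim_{t\to-\infty}\int_{M_t}\Phi>1 .
\end{equation}
If $\Omega$ had two non-parallel supporting hyperplanes, Proposition \ref{half} would confine the flow to a bounded distance from a subspace of codimension two. Covering by unit balls, we would get $|M_t\cap B_R(0)|\le CR^{n-1}$ for all $t$ and all $R\ge1$, and hence $\Theta=0$. Thus, in suitable coordinates $(x,y)\in\R\times\R^n$, we have $\Omega=\{a<x<b\}$ with $a$ finite and $b\le\infty$.

Put $b'=b$ if $b<\infty$. Otherwise let $b'$ be a number larger than the supremum of $x$ on the flow, which is finite by Proposition \ref{half}. Given $t$ and $R$, the two collars
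$$(a,a+\delta]\times\{|y|\le R\},\qquad[b'-\delta,b')\times\{|y|\le R\}$$
miss $M_t$ for small $\delta$, by properness. Each is either contained in $K_t$ or disjoint from it, and which case occurs does not depend on $R$.

Suppose that one of them is contained in $K_t$ for some $t$. The same then holds at all earlier times. At those times Lemma \ref{om}(ii), applied to $B=(a+\delta,b'-\delta)\times\{|y|<R\}$, gives
$$|M_t\cap\{|y|<R\}|\le\omega_nR^n+n\omega_n(b'-a)R^{n-1}\qquad\text{for all }R>0,$$
where $\omega_n$ is the volume of the unit $n$-ball. This implies $\Theta\le1$, contrary to \eqref{theta}.

So both collars are disjoint from $K_t$, for every $t$. Since the $K_t$ exhaust $\Omega$, this forces $b<\infty$. It also shows that $K_t$ does not accumulate at $\partial\Omega$.
\end{proof}

\section{A convexity theorem}
In this section $\{M_t\}$ is as in Proposition \ref{slab}, and $\Omega=\{a<x<b\}$. We first identify the minimal hypersurfaces that can arise as limits of the flow.

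We use the sheeting theorem of Schoen and Simon \cite[Theorem 1]{SS}. Let $\Gamma$ be a two-sided, embedded, stable minimal hypersurface in $\{|y|<R\}$ whose singular set $\overline\Gamma\setminus\Gamma$ has zero ${\cal H}^{n-2}$ measure there. If $|\Gamma|\le\Lambda R^n$ and $|x|\le\delta(n,\Lambda)R$ on $\Gamma$, then over $\{|y|<R/2\}$ the set $\overline\Gamma$ is a finite union of disjoint smooth graphs with curvature at most $C(n,\Lambda)/R$.

\begin{lemma}\label{static}
Let $K^j$ be translates of regions $K_{t_j}$ by vectors parallel to $\partial\Omega$. Let $\Gamma$ be a connected, two-sided, embedded minimal hypersurface of Euclidean space with ${\cal H}^{n-2}(\overline\Gamma\setminus\Gamma)=0$. Suppose that every relatively compact domain of $\Gamma$ is a smooth limit of normal graphs contained in $\partial K^j$. Then $\overline\Gamma$ is a hyperplane $\{x={\rm const}\}$.
\end{lemma}
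\begin{proof}
Let $\phi\ge0$ be smooth with compact support in a domain $\Gamma'\Subset\Gamma$, and let $f_j\to0$ be functions on $\Gamma'$ whose normal graphs lie in $\partial K^j$. After passing to a subsequence, we orient $\Gamma'$ by the limit of the outer normals of $K^j$.

For small $s>0$, let $F$ be the part outside $K^j$ of the region between the graphs of $f_j$ and $f_j+s\phi$. Over $\{\phi>0\}$ the first graph lies in $\partial^*F\cap\partial K^j$, and the second contains $\partial^*F\setminus\partial K^j$. By Lemma \ref{om}(i), the second graph has at least the area of the first. In the limit, the graph of $s\phi$ has at least the area of $\Gamma'$. Since $\Gamma$ is minimal,
$$\int_\Gamma|\nabla\phi|^2-|A|^2\phi^2\ge0,$$
where $A$ is the shape operator. The integral is unchanged when $\phi$ is replaced by $|\phi|$, so $\Gamma$ is stable.

Finally, $\Gamma$ lies in $\overline\Omega$ and inherits \eqref{growth}. We apply the sheeting theorem and let $R\to\infty$.
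\end{proof}

\subsection*{{\sc The case of bounded curvature: Ancient Flows.}}
Write $\nu_x=\langle\nu,\partial_x\rangle$, and let $\kappa_1\le\dots\le\kappa_n$ be the eigenvalues of $A=\nabla\nu$. With ${\cal L}=\partial_t-\Delta-|A|^2$, the standard evolution equations are
\begin{equation}\label{jacobi}
{\cal L}H=0,\qquad{\cal L}\nu_x=0,\qquad(\nabla_t-\Delta)A=|A|^2A .
\end{equation}
The last one implies ${\cal L}\kappa_1\ge0$ in the viscosity sense.

\begin{theorem}[Convexity of ancient flows]\label{ancient}
Let $\{M_t\}_{t\le0}$ sweep out a convex set $\Omega\ne\R^{n+1}$, and suppose that $|A|$ is bounded on the flow. Then $\Omega$ is a slab and every $K_t$ is convex.
\end{theorem}
\begin{proof}
By Proposition \ref{slab}, $\Omega=\{a<x<b\}$. Given points $X_j\in M_{t_j}$, translate time so that $t_j$ becomes $0$, and translate parallel to $\partial\Omega$ so that $X_j$ stays bounded. All derivatives of $A$ are bounded by the interior estimates of \cite{EH}. Hence a subsequence converges smoothly, in the pointed sense, to a flow of complete connected immersed hypersurfaces defined for $t\le0$, with $H\ge0$. We call it a \emph{limit along} $(X_j,t_j)$. Let ${\cal E}$ be the set of points of the original flow at which $|\nu_x|\le1/2$.

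\medskip
\noindent\emph{Step 1: $\inf_{\cal E}H>0$.} Otherwise there is a limit along points of ${\cal E}$ with $H=0$ at the base point. By the strong maximum principle $H\equiv0$, so the limit is a static minimal hypersurface. It is proper by \eqref{growth}. Its sheets do not cross, because the $M_t$ are embedded, and sheets that touch coincide by the maximum principle. So its image is a properly embedded, hence two-sided, minimal hypersurface $\Gamma$. The approximating sheets are ordered by their height over $\Gamma$, so they are single-valued graphs over relatively compact domains. Lemma \ref{static} gives $|\nu_x|\equiv1$ on $\Gamma$, a contradiction.

\medskip
Since $|A|$ is bounded, Step 1 shows that there is a least number $\beta\ge0$ such that $\kappa_1+\beta H\ge0$ on ${\cal E}$.

\medskip
\noindent\emph{Step 2: $\kappa_1+\beta H\ge0$ on the whole flow.} Put $q=-(\kappa_1+\beta H)$ and suppose that $q$ is positive somewhere. Then
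$$m:=\sup_{\{|\nu_x|>1/2\}}\frac{q}{|\nu_x|}$$
is positive and finite. Take a limit along a maximizing sequence. On this limit,
\begin{equation}\label{q}
q\le m|\nu_x|\ \text{ everywhere},\qquad q\le0\ \text{ where }|\nu_x|<1/2,
\end{equation}
and the closed set $Z=\{q=m|\nu_x|,\ |\nu_x|\ge1/2\}$ contains the base point at time $0$.

Near a point $(p,t)\in Z$ the function $\nu_x$ has a fixed sign. By \eqref{jacobi}, $m|\nu_x|-q$ is there a nonnegative viscosity supersolution of the heat equation. The strong maximum principle makes it vanish on $U\times(t-\delta,t]$, for some neighbourhood $U$ of $p$ and some $\delta>0$. On this set $q>0$, so $|\nu_x|\ge1/2$ by \eqref{q}. Thus $U\times(t-\delta,t]\subset Z$. By connectedness, $Z$ is the whole limit flow.

In particular $|\nu_x|\ge1/2$ on the limit. Its time slices are complete, so they are entire graphs over $\{x=0\}$ with slope at most $\sqrt3$. For such a flow $|A|^2\le C/(t-t_0)$ whenever $t_0<t$, by \cite{EH}. Letting $t_0\to-\infty$ gives $A\equiv0$, and so $q\equiv0$. This contradicts $q\ge m/2$ on $Z$.

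\medskip
\noindent\emph{Step 3: $\beta=0$.} Suppose that $\beta>0$. Take a limit along points of ${\cal E}$ at which $\kappa_1/H\to-\beta$. By Step 1, $H>0$ at its base point. By Step 2 the tensor $T=A+\beta H\,{\rm Id}$ is nonnegative, and its least eigenvalue vanishes at the base point. By the strong maximum principle this eigenvalue vanishes identically.

Choose an open subset of space-time on which $H>0$ and $T$ has constant rank. Let $V$ be a smooth local unit section of $\ker T$. Differentiating $TV=0$ gives
$$\langle(\nabla_tT)V,V\rangle=0,\qquad\langle(\Delta T)V,V\rangle=2\sum_i\langle T\nabla_iV,\nabla_iV\rangle .$$
Since $(\nabla_t-\Delta)T=|A|^2T$, the last sum is zero. As $T\ge0$, every $\nabla_iV$ lies in $\ker T$, so $\ker T$ is parallel on each time slice. Consequently the sectional curvature vanishes on every plane spanned by $V$ and a vector orthogonal to $\ker T$. The Gauss equation then gives $\kappa_1\kappa_n=0$. This is impossible, because $\kappa_1=-\beta H<0<\kappa_n$.

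\medskip
Thus $A\ge0$. Each $K_t$ is closed, connected and locally convex, and therefore convex.
\end{proof}

\subsection*{{\sc The case of Translating Graphs.}}
For graphs the curvature bound can be proved. The usual blow-up argument is not available in high dimensions, because of singular minimizing cones, so we take limits without rescaling.

We use the following facts about sets that locally minimize perimeter for a smooth metric on $\R^{n+1}$. We always work with their closed representatives.
\begin{itemize}
\item[(a)] A sequence of such sets subconverges to another one, in $L^1_{\rm loc}$ and with local Hausdorff convergence of the boundaries. The limit boundary is smooth outside a closed set of dimension at most $n-7$, and near its regular points the convergence is smooth \cite[Chapters 5 and 7]{Si1}.
\item[(b)] The components of the boundary are locally finite, and each has connected regular part. If two such sets are nested, a component of one boundary and a component of the other are either equal or disjoint \cite{Si2,Il}.
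\end{itemize}

\begin{lemma}\label{bounded}
A complete translating graph over a convex domain $D\ne\R^n$ has bounded curvature.
\end{lemma}
\begin{proof}
By \eqref{graph} and Proposition \ref{slab}, $\Omega=D\times\R$ is a slab $\{a<x<b\}$ and the epigraph $K$ is closed in $\R^{n+1}$. We claim that $K$ locally minimizes the weighted area \eqref{area} in $\R^{n+1}$. Since $\dv(\e^z\nu)=0$ in $\Omega$, it does so among competitors that differ from it in a compact subset of $\Omega$. Any other competitor differs from $K$ within some ball, and in a larger ball $K$ stays at positive distance from $\partial\Omega$. Since $\dv(\e^z\partial_x)=0$, cutting off the part of the competitor in that ball which lies outside a slightly narrower slab does not increase its weighted perimeter. The claim follows.

Suppose that $|A|(P_j)\to\infty$. Translate parallel to $\partial\Omega$ so that, along a subsequence, $P_j\to P$. The translates $K^j$ of $K$ are epigraphs of solutions $u_j$ of \eqref{eq}. They are still minimizers, because a translation multiplies \eqref{area} by a constant. By (a) we may assume that they converge to a minimizer $K^\infty$, with $P\in\partial K^\infty$ and
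\begin{equation}\label{up}
K^\infty+\tau\vec e_{n+1}\subseteq K^\infty\qquad\text{for all }\tau>0 .
\end{equation}
There are two possibilities.
\begin{itemize}
\item The vertical line through $P$ meets $\partial K^\infty$ only at $P$. By \eqref{up}, $P+\vec e_{n+1}$ is interior to $K^\infty$ and $P-\vec e_{n+1}$ is exterior to it. Hence, for large $j$, the $u_j$ are defined and uniformly bounded on a fixed ball about the projection of $P$. The interior gradient and curvature estimates \cite{EH}, applied to the graphical flows $u_j+t$, then bound $|A|(P_j)$.

\item The line contains a second point of $\partial K^\infty$. By \eqref{up}, the segment between the two points lies in $\partial K^\infty$. Let $\overline\Gamma$ be the component of $\partial K^\infty$ that contains it, and $\Gamma$ its regular part. For small $\tau>0$ the sets $\overline\Gamma$ and $\overline\Gamma+\tau\vec e_{n+1}$ meet, so they coincide by (b) and \eqref{up}. Thus $\vec e_{n+1}$ is tangent to the translating soliton $\Gamma$, which is therefore minimal for the Euclidean metric. By (a), (b) and Lemma \ref{static}, $\overline\Gamma$ is a hyperplane. So $P$ is a regular point of $\partial K^\infty$, the convergence is smooth near $P$, and again $|A|(P_j)$ is bounded.
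\end{itemize}
Both cases contradict the choice of $P_j$.
\end{proof}

\begin{theorem}[Convexity of translating graphs]\label{main}
Let $\Sigma\subset\R^{n+1}$ be a complete translating graph over a domain $D\ne\R^n$. Then $\Sigma$ is convex if and only if $D$ is convex. In that case $D$ is a slab of width at least $\pi$, and every such slab occurs.
\end{theorem}
\begin{proof}
The projection of a convex epigraph is convex. Conversely, let $D$ be convex. By Lemma \ref{bounded} and Theorem \ref{ancient}, $u$ is convex and $D=\{a<x<b\}$. The epigraph is closed, so $u\to+\infty$ at $\partial D$.

Every normal curvature of $\Sigma$ is now at most $H$. For the tangent vector $\partial_x+u_x\vec e_{n+1}$ this says that $(\arctan u_x)_x\le1$. Since $u_x$ increases from $-\infty$ to $+\infty$ across the slab, $b-a\ge\pi$.

Finally, for $\ell\ge1$ and a coordinate $y_1$ of $\R^n$ orthogonal to $x$, the tilted grim reaper $u=-\ell^2\log\cos(x/\ell)+\sqrt{\ell^2-1}\,y_1$ is a complete solution over a slab of width $\pi\ell$.
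\end{proof}

\section{Applications}
We now take $n=3$ and allow any speed $c>0$:
\begin{equation}\label{eqc}
\dv\frac{Du}{W}=\frac cW .
\end{equation}
A function $u$ solves \eqref{eqc} on $D$ if and only if $c\,u(\cdot/c)$ solves \eqref{eq} on $cD$. We need three results on minimal surfaces in $\R^3$.
\begin{itemize}
\item[(R)] A complete, connected, injectively immersed minimal surface of bounded curvature is proper \cite{Ro}.
\item[(HM)] Two disjoint, connected, properly immersed minimal surfaces are parallel planes \cite{HM}.
\item[(MR)] A connected, properly embedded minimal surface of bounded curvature has an embedded tubular neighbourhood of constant radius \cite{MR}.
\end{itemize}

\subsection{When the domain is not convex}
On a graph solving \eqref{eqc} one has $\Delta H+c\langle\nabla z,\nabla H\rangle+|A|^2H=0$. There is a universal constant $C_0$ such that
\begin{equation}\label{curv}
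|A|(P)\le C_0\max\{c,1/r\}
\end{equation}
whenever the closed intrinsic ball of radius $r$ about $P$ is compact. Indeed, otherwise the standard point selection and rescaling would give a complete, nonflat, two-sided minimal immersion in $\R^4$. By the Harnack inequality, $H$ divided by its value at the base point would converge to a positive Jacobi field. The limit would then be stable, and hence flat by the theorem of Chodosh and Li \cite{CL}.

\begin{lemma}\label{limit}
Let $u_j$ solve \eqref{eqc} with speeds $c_j\to c>0$, and let $p_j\to p$ be points of their domains. Suppose that the graphs contain compact intrinsic balls about $(p_j,u_j(p_j))$ with radii tending to infinity. Then a subsequence of the graphs of $u_j-u_j(p_j)$ converges smoothly, in the pointed sense, to one of the following:
\begin{itemize}
\item[(i)] a complete graph solving \eqref{eqc} over a domain that contains $p$;
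\item[(ii)] a covering of $\Gamma\times\R$, where $\Gamma\subset\R^3$ is a connected, properly embedded minimal surface through $p$ with $|A|\le C_0c$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{curv} there is a complete, connected, immersed limit with $|A|\le C_0c$. By the strong maximum principle, either $H>0$ or $H\equiv0$ on it.

If $H>0$, the vertical projection is a local diffeomorphism. It is injective, since otherwise it would fail to be injective on the approximating graphs.

If $H\equiv0$, the limit is a vertical cylinder over a complete minimal surface. Its sheets do not cross, so by the maximum principle this surface covers an injectively immersed one, which is proper by (R).
\end{proof}

The relation between complete graphs and minimal boundaries goes back to Jenkins and Serrin \cite{JS}; for translating graphs in $\R^3$ see \cite{Sh}.

\begin{theorem}\label{nec}
Let $u$ solve \eqref{eqc} on a domain $D\subsetneq\R^3$ and have complete graph. Then $u\to+\infty$ at $\partial D$, and one of the following holds:
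\begin{itemize}
\item $D$ is a slab of width at least $\pi/c$ and $u$ is convex.
\item $D$ is a component of $\R^3\setminus\Gamma$, where $\Gamma$ is a connected, nonflat, properly embedded minimal surface with $|A|\le C_0c$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $p\in\partial D$ and apply Lemma \ref{limit} with $u_j=u$ and $p_j\to p$. In case (i) the function $u$ would be defined on balls of fixed radius about the $p_j$, which is impossible. So we obtain a minimal surface $\Gamma_p\subset\overline D$ through $p$. It misses $D$, where $|Du|$ is locally bounded. Thus $\partial D$ is the union of the surfaces $\Gamma_p$.

The connected set $D$ lies on one side of each of them. By the maximum principle any two are therefore equal or disjoint. If all are planes, $D$ is a slab or a half-space, and Theorem \ref{main} and its proof give the first alternative, with $u\to+\infty$ at $\partial D$. Otherwise (HM) shows that they all coincide with one nonflat surface $\Gamma$, and $D$ is a side of $\Gamma$.

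It remains to find the boundary values in the second case. As in Lemma \ref{om}, the divergence theorem bounds the area of the graph in a ball $B\subset\R^4$ by $|\partial(B\cap(D\times\R))|<\infty$, and it follows that the graph is proper. So $|u|\to\infty$ at $\Gamma$, with a constant sign because $\Gamma$ is connected.

Suppose that $u\to-\infty$. By Lemma \ref{limit}, the field $\xi=Du/W$ approaches a unit normal at $\Gamma$, which must be the one pointing into $D$. Apply the divergence theorem between a compact piece of $\Gamma$ and a small deformation of it into $D$. Since $|\xi|\le1$ and $\dv\xi>0$, the deformation does not decrease area. As in Lemma \ref{static}, $\Gamma$ is stable. But a complete two-sided stable minimal surface in $\R^3$ is a plane \cite{FS}, a contradiction.
\end{proof}

By (HM), the second alternative cannot occur when $D$ lies in a half-space. This gives the following.

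\begin{corollary}\label{cor}
Every complete translating graph in $\R^4$ that lies on one side of a vertical hyperplane is convex.
\end{corollary}

\subsection{The Jenkins--Serrin problem.}
We now show that all the minimal surfaces in Theorem \ref{nec} occur, up to scale. The closest earlier construction that we know is that of Mramor and Payne \cite{MP}, who obtain ancient and eternal flows leaving certain unstable minimal hypersurfaces. The threshold below is analogous to the minimal speed of a Fisher--KPP front.

\begin{theorem}\label{suf}
Let $\Gamma\subset\R^3$ be a connected, nonflat, properly embedded minimal surface of bounded curvature, and let $D$ be either component of $\R^3\setminus\Gamma$. There is $c_*\in(0,\infty)$ such that $cD$ is the domain of a complete solution of \eqref{eq} if and only if $c\ge c_*$. None of these solutions is convex.
\end{theorem}
\begin{proof}
Let $J$ be the set of speeds $c>0$ for which \eqref{eqc} has a solution on $D$ with complete graph. We must show that $J=[c_*,\infty)$ with $0<c_*<\infty$. The last assertion is clear, since $D$ is not convex.

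Fix $p\in D$ and let $d$ be the distance to $\Gamma$. By (MR) there is $\delta>0$ such that $d$ is smooth on $D\cap\{d<2\delta\}$ and satisfies there
\begin{equation}\label{dist}
0\le-\Delta d=\frac{2\kappa^2d}{1-\kappa^2d^2}\le Cd ,
\end{equation}
where $\pm\kappa$ are the principal curvatures at the nearest point of $\Gamma$. For a function of the form $u=g(d)$,
\begin{equation}\label{gd}
W\dv\frac{Du}{W}=\frac{g''}{1+g'^2}+g'\,\Delta d .
\end{equation}

\medskip
\noindent\emph{Step 1: if in Lemma \ref{limit} the domains lie in $D$ and $p_j=p$, the limit is a complete graph over all of $D$.} By the maximum principle and (HM), $\Gamma$ is the only connected, properly embedded minimal surface in $\overline D$. Since $p\notin\Gamma$, case (ii) is excluded. So the limit is a complete graph over a domain $D'\subseteq D$. By Theorem \ref{nec}, $\partial D'$ is a union of properly embedded minimal surfaces. Hence $\partial D'=\Gamma$ and $D'=D$.

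\medskip
\noindent\emph{Step 2: if \eqref{eqc} has a smooth supersolution $w$ on $D$ with $w\to+\infty$ at $\Gamma$, then $c\in J$.} For an integer $k>|p|$ put $D_k=D\cap B_k(0)$. On $D_k$ the function $\overline u=\min\{w,k\}$ is a bounded supersolution.

Choose $0<\delta_k\le\min\{\delta,1/(4c)\}$ such that $w\ge k$ on $D_k\cap\{d\le\delta_k\}$. Let $v$ be the bowl soliton of speed $c$, lowered so that $v<\overline u$ on $D_k$. For $0<\eta\le\delta_k$ consider
$$g(d)=k-\frac1{2c}\log\Big(1+\frac d\eta\Big),\qquad0\le d\le\delta_k .$$
Then $g'\le-1$ and $g''=2cg'^2$. By \eqref{dist} and \eqref{gd}, $g(d)$ is a subsolution. Take $\eta$ so small that $g(\delta_k)<\inf_{D_k}v$. Define $\underline u=\max\{v,g(d)\}$ where $d<\delta_k$, and $\underline u=v$ on the rest of $D_k$. This is a continuous subsolution with $\underline u\le\overline u$, and both functions tend to $k$ at $\Gamma\cap B_k(0)$.

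Equation \eqref{eqc} satisfies the comparison principle and interior estimates, and its Dirichlet problem is solvable on balls \cite{Se}. Perron's method therefore gives a smooth solution $u_k$ on $D_k$ with $\underline u\le u_k\le\overline u$, namely the largest subsolution below $\overline u$.

The boundary of the graph of $u_k$ lies at height $k$ or over $\partial B_k(0)$. Its distance from $(p,u_k(p))$ is at least $\min\{k-w(p),\,k-|p|\}$, which tends to infinity. Lemma \ref{limit} and Step 1 now give $c\in J$.

\medskip
\noindent\emph{Step 3: conclusion.} Let $g$ be smooth on $(0,\infty)$, equal to $-\log d$ for $d\le\delta/2$ and constant for $d\ge\delta$. By \eqref{dist}, the right side of \eqref{gd} is bounded on $D$. So $w=g(d)$ is a supersolution for large $c$, and $J\neq\emptyset$ by Step 2.

If $c\in J$, the corresponding solution tends to $+\infty$ at $\Gamma$ by Theorem \ref{nec}, and it is a supersolution for every larger speed. Hence $[c,\infty)\subseteq J$.

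Theorem \ref{nec} also gives $c_*:=\inf J\ge\sup_\Gamma|A|/C_0>0$. Applying Lemma \ref{limit} and Step 1 to solutions with speeds decreasing to $c_*$, we find that $c_*\in J$.
\end{proof}

\begin{remark}{\rm
Theorem \ref{suf} applies to the catenoid, the helicoid, and every connected, nonflat, properly embedded triply periodic minimal surface. The last class gives complete mean convex translating solitons in $\R^4$ of infinite topological type. Products with $\R^{n-3}$ give complete nonconvex translating graphs for every $n\ge3$. We have not determined the value of $c_*$, nor the number of solutions over a given domain.}
\end{remark}

\end{document}
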